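\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bo}{\partial M}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}

\title[Generic rigidity from a small set of geodesics]{Generic boundary rigidity from an arbitrarily small open set of geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact manifold with boundary, of dimension at least three. For a residual set of smooth metrics, we prove that the germ of the scattering relation at a single geodesic without conjugate points determines the metric near that whole geodesic, up to isometry. The competing metric is any smooth metric whose corresponding geodesic has no conjugate points. The two metrics need not be close, and the conormal bundles of the available geodesics need not cover the cotangent bundle. The statement is false without genericity. As a consequence, a generic simple metric is determined everywhere by the travel times from an arbitrarily small open subset of the boundary. The theorem extends to fiberwise analytic Finsler metrics.
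\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n=m+1$. A covector $z=(a,p)\in T^*\bo$ with $|p|<1$ determines a unit speed geodesic $\gamma_z$ that enters $M$ at $a$ and whose momentum restricts to $p$ on $T_a\bo$. Suppose that $\gamma_z$ first returns to the boundary at time $T(z)$, at a point $b$, and that it does so transversally. If $q$ is the restriction of its momentum to $T_b\bo$, we set
\[
S_g(a,p)=(b,q).
\]
This is the \emph{scattering relation}. It is a symplectic map defined on an open subset of $T^*\bo$. We ask what can be recovered from the restriction of $S_g$ to an open set $\Gamma$, or from the boundary distance function $\rho_g$ on an open set of pairs. We put no condition on the size of these sets.

A metric is \emph{simple} if $\bo$ is strictly convex and any two points are joined by a unique geodesic, which has no conjugate points. Michel \cite{Mi} conjectured that such a metric is determined by $\rho_g$ on $\bo\times\bo$. This is known for surfaces \cite{PU}, near the Euclidean metric \cite{BI}, and for $n\ge3$ under a convex foliation condition \cite{SUV1,SUV2}. That condition can fail on simple manifolds \cite{Am,La}. See also \cite{V} for analytic metrics and \cite{Y} for a recent conditional result. In \cite{SU1}, Stefanov and Uhlmann proved uniqueness in a neighborhood of a generic simple metric, and for a generic set of pairs of metrics.

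The same authors then turned to incomplete data. In \cite{SU2} they proved generic s-injectivity of the linearized problem, which is the X-ray transform of 2-tensors restricted to $\Gamma$. In \cite{SU3} they deduced lens rigidity among metrics close to a generic one. Both papers use geodesics without conjugate points and make two further assumptions. One is topological. The other is that $\Gamma$ is \emph{complete}: every covector of $M$ is conormal to a geodesic in $\Gamma$. Completeness makes the linearized problem elliptic. The local results of \cite{SUV1,SUV2} also rest on ellipticity, and use the short geodesics in all tangential directions at a convex boundary point. When $\Gamma$ is a narrow beam, most covectors are invisible \cite{GU,Q}, the linearization is not Fredholm, and these methods do not apply.

We show that for generic metrics one can drop completeness, the topological assumption, and the closeness of the two metrics.

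\begin{definition}\label{def_simple}
A geodesic $\gamma_z$, with $z$ in the domain of $S_g$, is \textbf{simple} if it has no self-intersections and no conjugate points on $[0,T(z)]$.
\end{definition}

Geodesics close to a simple one are simple.

\begin{definition}\label{def_rigid}
The metric $g$ is \textbf{rigid along} a simple geodesic $\gamma=\gamma_{z_0}$ if the following holds. Let $\gamma'$ be a simple geodesic in any smooth compact Riemannian manifold with boundary $(M',g')$. Let $\iota_0,\iota_1$ be diffeomorphisms from neighborhoods in $\bo$ of the initial and final points of $\gamma$ onto neighborhoods in $\p M'$ of those of $\gamma'$. Assume that, under these identifications, $\gamma'$ has initial data $z_0$ and
\[
S_{g'}=S_g\quad\text{near } z_0 .
\]
Then there is an isometry from a neighborhood of $\gamma$ onto a neighborhood of $\gamma'$ that agrees with $\iota_0$ and $\iota_1$ on the boundary.
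\end{definition}

Neither the lengths of the geodesics nor the metric on the boundary is assumed to be known.

\medskip
\paragraph{\bf Example.} On $[0,1]\times\mathbf{T}^{m}$, take
\[
g_j=\d t^2+c_j(t)\,\d x^2,\qquad c_j(t)=1+\eps\cos(2\pi jt),\qquad j=1,2,\dots,
\]
with $0<\eps<1$. The lines $x=\text{const.}$ are simple geodesics. A geodesic with small momentum $p$ keeps that momentum. Its displacement in $x$ and its length are
\[
\int_0^1 \frac{p}{c_j}\Big(1-\frac{|p|^2}{c_j}\Big)^{-1/2}\d t,\qquad \int_0^1\Big(1-\frac{|p|^2}{c_j}\Big)^{-1/2}\d t .
\]
Neither depends on $j$. At $t=0$, the planes containing $\p_t$ have curvature $2\pi^2j^2\eps/(1+\eps)$, which does depend on $j$. So rigidity along a geodesic can fail, even for analytic metrics arbitrarily close to a flat one.
\medskip

Let $\mathcal G$ be either the space of all smooth metrics on $M$, or one conformal class of them. With the $C^\infty$ topology, $\mathcal G$ is a Baire space.

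\begin{theorem}\label{thm_main}
Let $n\ge3$. There is a residual set $\mathcal R\subset\mathcal G$ such that every $g\in\mathcal R$ is rigid along each of its simple geodesics.
\end{theorem}

The set $\mathcal R$ does not depend on the geodesic or on the competitor $(M',g')$, which is not required to be generic. The manifold $M$ may be trapping, and may have non-convex boundary and conjugate points along other geodesics. For distance data, the assumption that $\gamma'$ is simple follows from the data.

\begin{corollary}\label{cor_local}
Let $g\in\mathcal R$, with $\bo$ strictly convex. Let $a\ne b$ in $\bo$ be joined by a unique minimizing geodesic $\gamma$, and not be conjugate along it. Let $(M',g')$ be compact and connected, with strictly convex boundary. Suppose that neighborhoods of $a$ and $b$ in $\bo$ are identified with open subsets of $\p M'$, and that $\rho_{g'}=\rho_g$ near $(a,b)$. Then the identifications extend to an isometry from a neighborhood of $\gamma$ into $M'$.
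\end{corollary}

\begin{corollary}\label{cor_global}
Let $g\in\mathcal R$ be simple, and let $U\subset\bo$ be open and non-empty. Let $(M',g')$ be compact and connected, with strictly convex boundary $\p M'=\bo$. If
\[
\rho_{g'}=\rho_g\quad\text{on } U\times\bo,
\]
then there is an isometry $M\to M'$ fixing the boundary pointwise.
\end{corollary}

Simple metrics form an open set, so Corollary~\ref{cor_global} applies to a residual subset of them. It does not settle Michel's conjecture for every simple metric. We also prove no stability estimate.

The idea of the proof is that the data of a generic metric reveal which geodesics pass through a common point. A small, rapidly oscillating perturbation of $g$ at a point leaves an oscillation in $S_g$. Its frequency corresponds to a Jacobi field vanishing at that point. We show that a competitor can produce such an oscillation only if its own Jacobi field vanishes somewhere too.

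The difficulty is that Baire's theorem gives control of only a fixed number $k$ of derivatives of the competitor, while the perturbation must be small in $C^\ell$ with $\ell\gg k$. The competitor may therefore contain oscillations far stronger than the one we try to detect, and a narrow beam does not see most of them. The key is Proposition~\ref{pr_fiber}. It shows that the flow of the competitor is as regular \emph{in the momentum variables} as the data are, up to a fixed loss, however rough it is in the base variables.

Some ingredients are familiar. High frequency perturbations of the metric were used by Ceki\'c and Lefeuvre \cite{CL} to prove generic injectivity in an elliptic setting. We smooth coefficients at the square root of the wavelength, as in Smith \cite{Sm}. The gain in Lemma~\ref{lemma_prop} is of the kind found in Bony's theory \cite{Bo}. Lemma~\ref{lemma_virial} is a virial estimate, related to the transfer of regularity in kinetic equations \cite{Bou}. None of these works is needed for the proofs. Section~\ref{sec_finsler} treats Finsler metrics.

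\section{Preliminaries}\label{sec_prel}

\subsection{Jacobi fields and the space of geodesics}
We denote arc-length by $\tau$ and set $\pi(z,\tau)=\gamma_z(\tau)$. The map $\pi$ is a submersion, because $(z,\tau)\mapsto(\gamma_z(\tau),\dot\gamma_z(\tau))$ is a local diffeomorphism into the unit sphere bundle. Let $\beta$ be the canonical 1-form of $T^*\bo$, and $\omega=\d\beta$. Tangent vectors $v\in T_z(T^*\bo)$ correspond to normal Jacobi fields along $\gamma_z$. Those vanishing at time $\tau$ form the Lagrangian subspace
\[
V(z,\tau)=\{v;\ \d_z\pi(v)\text{ is parallel to }\dot\gamma_z(\tau)\}.
\]
There are no conjugate points on $\gamma_z$ exactly when these subspaces are pairwise transversal. The space $V(z,0)$ is the vertical subspace, and $V(z,T(z))$ is the preimage of the vertical subspace under $\d S_g$. Both are therefore determined by the data.

The Liouville form is invariant under the geodesic flow, so the momentum of $\gamma_z$ applied to $\d\pi$ equals $\d\tau+\beta$. Hence
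\begin{equation}\label{dpi}
\d\pi(v,\delta\tau)=(\delta\tau+\beta(v))\,\dot\gamma_z(\tau),\qquad v\in V(z,\tau).
\end{equation}

\subsection{Reduction to a time dependent Hamiltonian}\label{sec_ham}
Let $(t,x)\in\R\times\R^m$ be coordinates near a piece of a geodesic $\gamma$, with $\d t(\dot\gamma)>0$. The unit covectors close to the momentum of $\gamma$ can be written as $p\cdot\d x-H(t,x,p)\,\d t$. Here $H$ is analytic in $p$, and $H_{pp}>0$. The geodesics close to $\gamma$, parameterized by $t$, are the trajectories of
\[
X=\p_t+H_p\cdot\p_x-H_x\cdot\p_p .
\]
The space $V$ at a given time consists of the solutions $(\delta x,\delta p)$ of the linearized system with $\delta x=0$ at that time. A non-trivial solution has only simple zeros of $\delta x$, because $\delta\dot x=H_{pp}\,\delta p$ at a zero.

The next fact is standard.

\begin{lemma}\label{lemma_finite}
If $W\subset T_z(T^*\bo)$ is Lagrangian, then $W\cap V(z,\tau)\ne0$ for finitely many $\tau\in[0,T(z)]$ only.
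\end{lemma}

\begin{proof}
Otherwise, in coordinates as above, there are times $t_j\to t_0$, $t_j\ne t_0$, and unit vectors $v_j\in W$ with $\delta x_j(t_j)=0$. We may assume that $v_j\to v$. Then $\delta x(t_0)=0$ and $\delta p(t_0)\ne0$. Evaluating $\omega(v_j,v)=0$ at time $t_0$ gives
\[
0=\delta x_j(t_0)\cdot\delta p(t_0)=(t_0-t_j)\big(H_{pp}\,\delta p(t_0)\cdot\delta p(t_0)+o(1)\big),
\]
which contradicts $H_{pp}>0$.
\end{proof}

\subsection{A countable family of classes of competitors}
From now on $z=(x,p)\in\R^{2m}$, and we fix
\[
k=2m+7 .
\]
For a Hamiltonian $H(t,z)$ on $[0,1]\times\R^{2m}$, let $\Phi_{t',t}$ be its flow from time $t$ to time $t'$. Let $N\geq1$ be an integer, and let $K\subset\{|z|<N\}$ be an open ball. We denote by $\mathcal H(N,K)$ the set of smooth real $H$ supported in $|z|\le N$ such that
\begin{equation}\label{H1}
|\p_{t,x}^{\nu}\p_p^\alpha H|\le N^{|\alpha|+1}(\alpha!)^2\qquad\text{for }|\nu|\le k\text{ and all }\alpha,
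\end{equation}
and such that, along each trajectory starting in $K$ at time $0$,
\begin{equation}\label{H2}
\Big|\det\frac{\p x(t')}{\p p(t)}\Big|\ge\frac{|t'-t|^m}{N},\qquad t,t'\in[0,1].
\end{equation}
Letting $t'\to t$, we see that $|\det H_{pp}|\ge1/N$ on those trajectories. The exact form of the bound \eqref{H1} is unimportant. What matters is that one integer controls all derivatives in $p$.

\begin{lemma}\label{lemma_model}
Let $\gamma'$ be a simple geodesic in $(M',g')$ with initial data $z_*$. Fix charts of $\p M'$ at its two endpoints. After composing the second chart with a reflection if necessary, there are $H$ and $N$ with the following property. For every small enough ball $K\ni z_*$, we have $H\in\mathcal H(N,K)$, the trajectories starting in $K$ represent the geodesics of $g'$ as in Section~\ref{sec_ham}, and $\Phi_{1,0}=S_{g'}$ on $K$.
\end{lemma}

\begin{proof}
Choose tubular coordinates $(t,x)$, $0\le t\le1$, around $\gamma'$, in which the boundary is given by $t=0,1$. At each end, $x$ differs from the given chart by a germ of a diffeomorphism of $\R^m$. After a reflection, the two germs have the same orientation, and can be joined by a smooth path of germs. So we may assume that $x$ restricts to the given charts.

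Let $(t,z(t))$ be the lift of $\gamma'$. The Hamiltonian of Section~\ref{sec_ham} is defined near this curve, and extends holomorphically in $p$, smoothly in $(t,x)$. Multiply it by $\chi(z-z(t))$, where $\chi$ is a cutoff of Gevrey class 2 with small support, equal to $1$ near $0$. The Cauchy estimates give \eqref{H1}. The matrix $(t'-t)^{-1}\p x(t')/\p p(t)$ extends continuously to $t'=t$, where it equals $H_{pp}$. It is invertible along $\gamma'$ because there are no conjugate points. This gives \eqref{H2} by compactness.
\end{proof}

Given a covector $\zeta=(\xi,\eta)$ at $z$, dual to $(x,p)$, and a time $t_0$, let $\zeta(t)=(\xi(t),\eta(t))$ be the covector at $\Phi_{t,t_0}(z)$ whose pull-back by $\Phi_{t,t_0}$ is $\zeta$. We call it the \emph{transported covector}, and we call $\eta(t)$ its \emph{vertical part}. Since the flow is symplectic, $(\delta x,\delta p)=(-\eta,\xi)$ solves the linearized system. Also, $\eta(t)=0$ exactly when $\zeta(t)$ annihilates the vertical subspace.

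\section{Regularity in the momentum variables}\label{sec_fiber}

In this section $H\in\mathcal H(N,K)$, and $w(t,z)$ is a smooth real solution of
\[
Xw=0,\qquad w(0)\in C_0^\infty(K).
\]
Then $w(t)$ is supported in $|z|\le N$, and its $L^2$ norm is constant. Let $\|\cdot\|$ be the norm of $L^2(\R^{2m})$, and let $\|\cdot\|_{(r)}$ be the Sobolev norm of order $r$. For an integer $s\geq0$, set
\[
[w]_s^2=\sum_{|\alpha|\le s}\int_0^1\|\p_p^\alpha w(t)\|^2\,\d t .
\]
All constants are uniform in $H\in\mathcal H(N,K)$ and in $w$.

\begin{proposition}\label{pr_fiber}
For every $s\ge1$,
\[
[w]_s\le C_{s,N}\big(\|w(0)\|_{(s+m+1)}+\|w(1)\|_{(s+m+1)}\big).
\]
\end{proposition}

Note that $s$ is arbitrary while $k$ is fixed. We prove the proposition after three lemmas. The first two deal with frequencies whose vertical part is not small.

\begin{lemma}\label{lemma_prop}
Let $t_0\in[0,1]$ and $t_1\in\{0,1\}$. Let $a\in C_0^\infty(\R^{2m})$, and let $\psi$ be real and smooth near $\supp a$. Suppose that for each $z\in\supp a$, the covector $\d\psi(z)$, transported from time $t_0$, satisfies $|\eta(t)|\ge c>0$ for $t$ between $t_0$ and $t_1$. Then for all integers $r,s\geq0$ and all $\lambda\ge\lambda_0$,
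\begin{equation}\label{prop}
\Big|\int w(t_0)\,a\,e^{\i\lambda\psi}\,\d z\Big|\le C\lambda^{-r}\|w(t_1)\|_{(r)}+C\lambda^{-s-m-2}[w]_s .
\end{equation}
The constants $C$, $\lambda_0$ depend only on $N,c,r,s$, on the size of $\supp a$, and on bounds for the derivatives of $a$ and $\psi$.
\end{lemma}

\begin{proof}
Let $H^\lambda$ be the convolution of $H$ in the variable $x$ with $\lambda^{m/2}\varrho(\lambda^{1/2}x)$. Here $\varrho\in C_0^\infty$ has integral $1$, and its moments of orders $1,\dots,k$ vanish. By \eqref{H1},
\begin{equation}\label{smooth}
|\p_p^\alpha\nabla_z(H-H^\lambda)|\le C_\alpha\lambda^{-(k-1)/2},\qquad |\p_z^\alpha\nabla_z^2H^\lambda|\le C_\alpha\lambda^{|\alpha|/2}.
\end{equation}
Let $X^\lambda$ and $\Phi^\lambda$ be the vector field and the flow of $H^\lambda$. In the variable $\lambda^{1/2}z$, all derivatives of positive order of the Hamilton field are bounded. Therefore
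\[
|\p_z^\alpha\nabla_z\Phi^\lambda_{t',t}|\le C_\alpha\lambda^{|\alpha|/2}.
\]
Moreover, $\Phi^\lambda\to\Phi$ in $C^1$ as $\lambda\to\infty$, uniformly in $H$. Set
\[
a_t=a\circ\Phi^\lambda_{t_0,t},\qquad \psi_t=\psi\circ\Phi^\lambda_{t_0,t},\qquad \varphi=a_te^{\i\lambda\psi_t}.
\]
Then $X^\lambda\varphi=0$. For large $\lambda$, and $t$ between $t_0$ and $t_1$, we have $|\p_p\psi_t|\ge c/2$ on $\supp a_t$.

Call $b$ an amplitude if it is supported in $\supp a_t$ and $|\p_p^\alpha b|\le C_\alpha\lambda^{|\alpha|/2}$ for all $\alpha$. Write $I(b,v)=\int e^{\i\lambda\psi_t}\,b\,v\,\d z$. One integration by parts with the field $|\p_p\psi_t|^{-2}\p_p\psi_t\cdot\p_p$ gives
\[
I(b,v)=\lambda^{-1/2}I(b_0,v)+\lambda^{-1}\sum_{j=1}^mI(b_j,\p_{p_j}v),
\]
with new amplitudes $b_0,\dots,b_m$. Repeat this on each term until its factor is at most $\lambda^{-s}$. By then at most $s$ derivatives have fallen on $v$. Thus
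\begin{equation}\label{osc}
|I(b,v)|\le C\lambda^{-s}\sum_{|\alpha|\le s}\|\p_p^\alpha v\| .
\end{equation}

Since $X$ is divergence free and $Xw=0$,
\[
\frac{\d}{\d t}\int w\varphi\,\d z=\int w\,(X-X^\lambda)\varphi\,\d z .
\]
By \eqref{smooth}, $(X-X^\lambda)\varphi=\lambda^{1-(k-1)/2}e^{\i\lambda\psi_t}b$ with an amplitude $b$, and $1-(k-1)/2=-m-2$. Integrate from $t_0$ to $t_1$. Apply \eqref{osc} under the time integral, and apply it with $r$ in place of $s$ to the term at $t_1$. This gives \eqref{prop}.
\end{proof}

\begin{lemma}\label{lemma_side}
For each $\kappa\in(0,1)$ there is $c>0$ with the following property. Let $\zeta(t)$ be transported along a trajectory starting in $K$, with $|\zeta(t_0)|=1$ and $|\eta(t_0)|\ge\kappa$. Then $|\eta(t)|\ge c$ on at least one of the intervals $[0,t_0]$, $[t_0,1]$.
\end{lemma}

\begin{proof}
Suppose that $|\eta(t_1)|,|\eta(t_2)|<c\le\kappa/2$, with $t_1\le t_0\le t_2$. Since $\dot\eta$ is bounded, $t_2-t_1\ge\kappa/C$. We have
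\[
\eta(t_2)=\frac{\p x(t_2)}{\p x(t_1)}\,\eta(t_1)-\frac{\p x(t_2)}{\p p(t_1)}\,\xi(t_1).
\]
By \eqref{H2}, $|\zeta(t_1)|\le C\kappa^{-m}c$. On the other hand $|\zeta(t_1)|\ge1/C$. This is impossible if $c$ is small.
\end{proof}

The remaining frequencies have $|\xi|\gg|\eta|$. There $|\eta|$ is convex along the flow, and the next lemma exploits this. Set
\[
B_s^2=\sum_{|\alpha|\le s-1}\int_0^1\|\nabla_x\p_p^\alpha w(t)\|^2\,\d t,\qquad B_0=0 .
\]

\begin{lemma}\label{lemma_virial}
For every $s\ge1$, we have $B_s\le C\big([w]_s+\|w(0)\|_{(s)}+\|w(1)\|_{(s)}\big)$.
\end{lemma}

\begin{proof}
The operator $L=H_p\cdot\p_x-H_x\cdot\p_p$ is skew-adjoint, and $\p_tw=-Lw$. Let $P=(-\Delta_p)^s$ and $E(t)=(Pw,w)$. Then
\[
E'=([L,P]w,w),\qquad E''=\big([L,[L,P]]w,w\big)+\big([\p_tL,P]w,w\big).
\]

Call a differential operator \emph{negligible} if it is a sum of terms $f\,\p_x^\nu\p_p^\alpha$ of one of the two types
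\[
|\nu|\le1,\ \ |\nu|+|\alpha|\le2s,\qquad\text{or}\qquad |\nu|=2,\ \ |\nu|+|\alpha|\le2s-1,
\]
where all $p$-derivatives of $f$ and of $\nabla_xf$ are bounded. For such an operator $Q$,
\begin{equation}\label{negl}
\int_0^1|(Qw,w)|\,\d t\le C(B_s+[w]_s)(B_{s-1}+[w]_s).
\end{equation}
Indeed, for a term of the first type, move at most $s$ of the $p$-derivatives to the second factor. For a term of the second type, move one $x$-derivative and at most $s-2$ of the $p$-derivatives. In both cases this leaves at most $s$ derivatives on the first factor, at most one of them in $x$.

The operators $[L,P]$ and $[\p_tL,P]$ have order at most $2s$ and contain at most one $x$-derivative. So they are negligible, and $|E'(t)|\le C\|w(t)\|_{(s)}^2$.

The operator $[L,[L,P]]$ has order at most $2s$ and contains at most two $x$-derivatives. Its coefficients involve at most two $x$-derivatives of $H$. Its principal symbol is the second derivative of $|\eta|^{2s}$ along the cotangent lift of $L$. Along that lift, $\dot\zeta$ is linear in $\zeta$, and $\dot\eta=-H_{pp}\xi$ plus a term linear in $\eta$. So the part of the principal symbol that is quadratic in $\xi$ equals
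\[
2s\,|\eta|^{2s-2}|H_{pp}\xi|^2+4s(s-1)\,|\eta|^{2s-4}(\eta\cdot H_{pp}\xi)^2 .
\]
This is a sum of squares of polynomials of degree $s$ that are linear in $\xi$. Let $R_j$ be the corresponding differential operators. Then $[L,[L,P]]-\sum R_j^*R_j$ is negligible. Since $H_{pp}$ is uniformly invertible on $\supp w$, the squares coming from the first term give
\[
\sum_j\|R_jw\|^2\ge\frac1C\sum_{|\alpha|=s-1}\|\nabla_x\p_p^\alpha w\|^2 .
\]
Integrating $E''$ over $[0,1]$ and using \eqref{negl}, we obtain
\[
B_s^2\le B_{s-1}^2+C\|w(0)\|_{(s)}^2+C\|w(1)\|_{(s)}^2+C(B_s+[w]_s)(B_{s-1}+[w]_s).
\]
The lemma follows by induction on $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr_fiber}]
Set $D=\|w(0)\|_{(s+m+1)}+\|w(1)\|_{(s+m+1)}$, and let $\hat w(t,\zeta)$ be the Fourier transform of $w$ in $z$. Then
\begin{equation}\label{planch}
[w]_s^2\le CD^2+C\int_0^1\!\!\int|\eta|^{2s}|\hat w(t,\zeta)|^2\,\d\zeta\,\d t .
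\end{equation}
We split the integral into three regions.

On $|\eta|\le\kappa|\zeta|$, with $\kappa\le1/2$, we have $|\eta|^{2s}\le2\kappa^2|\xi|^2|\eta|^{2s-2}$. By Lemma~\ref{lemma_virial}, this region contributes at most $C\kappa^2([w]_s^2+D^2)$ to the right side of \eqref{planch}. Fix $\kappa$ so that $C\kappa^2\le1/4$.

Next let $|\eta|>\kappa|\zeta|$ and $|\zeta|\ge R$. Take a finite partition of unity $\{a_j\}$ on $|z|\le N$, with supports of small diameter. Fix $t_0$, and suppose that $\supp a_j$ meets $\supp w(t_0)$ at some point. Lemma~\ref{lemma_side}, applied to $\zeta/|\zeta|$ at that point, selects an endpoint $t_1\in\{0,1\}$. The flows are uniformly bounded in $C^2$. So if the diameter is small enough, in terms of $\kappa$ and $N$, the same lower bound holds with $c/2$ at every point of $\supp a_j$. Apply Lemma~\ref{lemma_prop} with $\lambda=|\zeta|$, $\psi=-z\cdot\zeta/|\zeta|$ and $r=s+m+1$, and sum over $j$. For $R$ large, this gives
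\[
|\hat w(t_0,\zeta)|\le C|\zeta|^{-s-m-1}D+C|\zeta|^{-s-m-2}[w]_s .
\]
Since $\zeta\in\R^{2m}$, this region contributes at most $CD^2+CR^{-4}[w]_s^2$. Fix $R$ so that $CR^{-4}\le1/4$.

The region $|\zeta|\le R$ contributes at most $CR^{2s}\|w(0)\|^2$. Since $[w]_s$ is finite, the terms containing it can be absorbed into the left side of \eqref{planch}.
\end{proof}

\section{Oscillating perturbations of the metric}\label{sec_osc}

Fix a countable atlas of $\bo$ that is closed under composition with a reflection of $\R^m$. Choose two of its charts, one for the initial points and one for the final points. In these charts $S_g$ is a map between open subsets of $\R^{2m}$. Choose also an integer $N$, and open balls $K\subset\{|z|<N\}$ and $Z\subset\R^{2m}$ with rational centers and radii. There are countably many such choices.

For each choice, let $\mathcal E$ be the set of those $g\in\mathcal G$ for which there is $H\in\mathcal H(N,K)$ such that:

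(i) $S_g$ is defined on $K$, and $S_g=\Phi_{1,0}$ there;

(ii) each $\zeta\in Z$, transported by $H$ from any point of $K$ at time $0$, satisfies $|\eta(t)|\ge1/N$ for all $t\in[0,1]$;

(iii) there are $z_*\in K$, $\zeta_*\in Z$ and $\tau_*\in(0,T(z_*))$ such that the $g$-geodesic $\gamma_{z_*}$ is simple and $\zeta_*$ annihilates $V(z_*,\tau_*)$.

\noindent In words, some Jacobi field vanishes at an interior point for $g$, but nowhere for a competitor with the same data.

\begin{proposition}\label{pr_meagre}
The set $\mathcal E$ is nowhere dense in $\mathcal G$.
\end{proposition}

\begin{proof}
Suppose that $\mathcal E$ is dense in a non-empty open set $\mathcal O$. Pick $g\in\mathcal E\cap\mathcal O$, and let $z_*,\zeta_*,\tau_*$ be as in (iii). For some $\ell$, the set $\mathcal O$ contains all elements of $\mathcal G$ that are close enough to $g$ in $C^\ell$. Set
\[
s=2\ell+1,\qquad r=s+m+1 .
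\]

\smallskip
\emph{The perturbation.} Choose coordinates $(t,x)$ centered at $\gamma_{z_*}(\tau_*)$ as in Section~\ref{sec_ham}. Near $z_*$ we have $S_g=G_+\circ G_-$, where $G_-$ follows the geodesics from the boundary to the slice $t=0$, and $G_+$ follows them from that slice to the boundary. Both maps are symplectic. Set $y_*=G_-(z_*)$. By (ii) and (iii), there is $\xi\in\R^m\setminus0$ such that
\begin{equation}\label{zeta}
\zeta_*=G_-^*(\xi\cdot\d x)\quad\text{at } z_* .
\end{equation}
Let $\chi_0\in C_0^\infty(\R^m)$ have small support, with $\chi_0(0)=1$. Let $\chi_1\in C_0^\infty((-1,1))$ have integral $1$. Define
\[
g_\lambda=(1+u_\lambda)^2g,\qquad u_\lambda(t,x)=\lambda^{-s-m}\chi_0(x)\chi_1(\lambda^2t)\cos(\lambda\xi\cdot x).
\]
Since $s>2\ell$, we have $g_\lambda\in\mathcal O$ for large $\lambda$.

Let $H_g$ be the Hamiltonian of $g$ in these coordinates. The unit covectors of $(1+u)^2g$ are those of $g$-length $1+u$. So its Hamiltonian is a smooth function of $(t,x,p,u)$ of the form
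\[
H_g+u\,h(t,x,p)+O(u^2),
\]
where $h=-1/\d t(\dot\gamma)\ne0$. Since $\gamma_{z_*}$ has no self-intersections, the geodesics close to it meet $\supp u_\lambda$ only while they cross this chart. Hence, in a neighborhood of $z_*$ that does not depend on $\lambda$,
\[
S_{g_\lambda}=G_+\circ\Theta_\lambda\circ G_- .
\]
Here $\Theta_\lambda$ is the flow, from $t=-\lambda^{-2}$ to $t=\lambda^{-2}$, of the difference of the two Hamiltonians composed with the flow of $H_g$ from time $0$ to time $t$.

The Hamilton field generating $\Theta_\lambda$ is $O(\lambda^{-s-m+1+j})$ in $C^j$, and acts for a time $2\lambda^{-2}$. So the time integral of its $C^j$ norm is $O(\lambda^{j-r})$. It follows that $\Theta_\lambda^{\pm1}$ are bounded in $C^r$ and tend to the identity in $C^1$. During this time the flow of $H_g$ is $O(\lambda^{-2})$ close to the identity in $C^1$, so the phase $\lambda\xi\cdot x$ changes by $O(\lambda^{-1})$. The first Picard iterate therefore gives, uniformly near $y_*$,
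\begin{equation}\label{kick}
\Theta_\lambda^{-1}(x,p)=\Big(x,\ p-\lambda^{-r}\chi_0(x)\,h(0,x,p)\sin(\lambda\xi\cdot x)\,\xi\Big)+O(\lambda^{-r-1}).
\end{equation}

\smallskip
\emph{The competitors.} Choose a real $w_*\in C_0^\infty$, supported close to $y_*$, such that $\xi\cdot\p_pw_*(y_*)\ne0$ and $w^0:=w_*\circ G_-$ belongs to $C_0^\infty(K)$. Since $\mathcal E$ is dense in $\mathcal O$, there are metrics $\tilde g_\lambda\in\mathcal E$ as close to $g_\lambda$ in $C^\infty$ as we please. Choose them so that $S_{\tilde g_\lambda}$ and its inverse are within $\lambda^{-r-1}$ of $S_{g_\lambda}$ and its inverse, in $C^r$, on fixed neighborhoods of $\supp w^0$ and of $S_g(\supp w^0)$.

Let $H_\lambda\in\mathcal H(N,K)$ be a Hamiltonian satisfying (i) and (ii) for $\tilde g_\lambda$. Let $w_\lambda$ solve its transport equation with $w_\lambda(0)=w^0$. Then $w_\lambda(1)=w^0\circ S_{\tilde g_\lambda}^{-1}$. So $\|w_\lambda(1)\|_{(r)}$ is bounded, and
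\begin{equation}\label{exit}
w_\lambda(1)\circ G_+=w_*\circ\Theta_\lambda^{-1}+O(\lambda^{-r-1}).
\end{equation}
By Proposition~\ref{pr_fiber},
\begin{equation}\label{bounded}
[w_\lambda]_s\le C,
\end{equation}
with $C$ independent of $\lambda$.

\smallskip
\emph{The contradiction.} Let $a_*\ge0$ be a smooth cutoff supported very close to $y_*$, with $a_*(y_*)>0$. Set
\[
a=a_*\circ G_+^{-1},\qquad \psi=(\xi\cdot x)\circ G_+^{-1},\qquad J_\lambda=\int w_\lambda(1)\,a\,e^{\i\lambda\psi}\,\d z .
\]
The map $G_+$ preserves volume. By \eqref{kick} and \eqref{exit},
\[
J_\lambda=\int\Big(w_*-\lambda^{-r}\chi_0h\,(\xi\cdot\p_pw_*)\sin(\lambda\xi\cdot x)\Big)a_*e^{\i\lambda\xi\cdot x}\,\d z+O(\lambda^{-r-1}).
\]
The oscillating terms are $O(\lambda^{-\infty})$, and we get
\begin{equation}\label{lower}
J_\lambda=-\frac{\i}{2}\,\lambda^{-r}\int a_*\chi_0h\,(\xi\cdot\p_pw_*)\,\d z+O(\lambda^{-r-1}).
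\end{equation}
The last integral is not zero if $\supp a_*$ is small enough.

On the other hand, $S_{\tilde g_\lambda}\to S_g$ in $C^1$ near $z_*$. By \eqref{zeta}, if $\supp a_*$ is small and $\lambda$ is large, then $S_{\tilde g_\lambda}$ pulls back the covectors $\d\psi(z)$, $z\in\supp a$, to covectors in $Z$ based in $K$. By (ii), Lemma~\ref{lemma_prop} applies to $H_\lambda$ with $t_0=1$, $t_1=0$ and $c=1/N$. Together with \eqref{bounded}, it gives
\[
|J_\lambda|\le C\lambda^{-r-1}\|w^0\|_{(r+1)}+C\lambda^{-s-m-2}[w_\lambda]_s\le C\lambda^{-r-1}.
\]
This contradicts \eqref{lower}.
\end{proof}

\section{Proof of Theorem~\ref{thm_main} and its corollaries}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $\mathcal R$ be the complement of the union of the countably many sets $\mathcal E$. It is residual by Proposition~\ref{pr_meagre}. Let $g\in\mathcal R$, and let $z_0$, $(M',g')$, $\iota_0$, $\iota_1$ be as in Definition~\ref{def_rigid}. Objects related to $g'$ carry a prime. Let $\Gamma$ be a small ball around $z_0$ on which $S_g=S_{g'}$, and such that $\gamma_z$ and $\gamma_z'$ are simple for $z\in\Gamma$. Set
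\[
\mathcal D=\{(z,\tau);\ z\in\Gamma,\ 0\le\tau\le T(z)\},
\]
and define $\mathcal D'$ in the same way.

\smallskip
\emph{Step 1: the Jacobi fields vanish together.} We claim that
\begin{equation}\label{incl}
V(z,\tau)\subset\bigcup_{0\le\tau'\le T'(z)}V'(z,\tau'),\qquad z\in\Gamma,\quad 0<\tau<T(z).
\end{equation}
Suppose that $v\in V(z,\tau)$ is not in this union. All these spaces are Lagrangian, so the covector $\zeta_*=\omega(v,\cdot)$ annihilates $V(z,\tau)$ and annihilates none of the $V'(z,\tau')$. Transfer two charts of our atlas to $\p M'$ by $\iota_0$, $\iota_1$, and apply Lemma~\ref{lemma_model} to $\gamma_z'$. For the resulting $H$, the vertical part of the transported covector $\zeta_*(t)$ never vanishes. So (i)--(iii) hold for small rational balls $K\ni z$, $Z\ni\zeta_*$ and a large $N$. This contradicts $g\in\mathcal R$.

By Lemma~\ref{lemma_finite}, only finitely many $V'(z,\tau')$ meet $V(z,\tau)$ non-trivially. A real vector space is not a finite union of proper subspaces. So \eqref{incl} implies
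\begin{equation}\label{match}
V(z,\tau)=V'(z,\tau')\quad\text{for some }\tau'=\tau'(z,\tau).
\end{equation}
Since $S_g=S_{g'}$, this also holds at the endpoints, with $\tau'(z,0)=0$ and $\tau'(z,T(z))=T'(z)$.

Neither geodesic has conjugate points. Hence $\tau'$ is unique and is injective in $\tau$. It is continuous because its graph is closed. So it is increasing in $\tau$, and $\Lambda(z,\tau)=(z,\tau'(z,\tau))$ is a homeomorphism $\mathcal D\to\mathcal D'$.

To see that $\Lambda$ is smooth in the interior, choose locally a smooth non-vanishing section $v(z,\tau)\in V(z,\tau)$. Then $\tau'$ is a simple zero of the corresponding Jacobi field of $g'$, and the implicit function theorem applies to one of its components. The same argument applies to $\Lambda^{-1}$. So $\Lambda$ is a diffeomorphism of the interiors.

\smallskip
\emph{Step 2: concurrent geodesics remain concurrent.} Set $u=\tau'(z,\tau)-\tau$. A vector $(v,\delta\tau)$ tangent to a fiber of $\pi$ has $v\in V(z,\tau)$, and $\delta\tau=-\beta(v)$ by \eqref{dpi}. By \eqref{match} and the analog of \eqref{dpi} for $g'$,
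\begin{equation}\label{fiber}
\d(\pi'\circ\Lambda)=\dot\gamma'_z(\tau')\,\d u\quad\text{on the fibers of }\pi .
\end{equation}
Suppose that $\d u\ne0$ at some interior point of a fiber. By \eqref{fiber}, near that point of the fiber we have $\pi'\circ\Lambda=c(u)$ for a curve $c$ in $M'$, and $\dot c(u)=\dot\gamma_z'(\tau')$. So both $\gamma'_z(\tau')$ and $\dot\gamma'_z(\tau')$ are constant on a level set of $u$ in the fiber. These data determine $(z,\tau')$, and hence $(z,\tau)$. But the level set has dimension $m-1\ge1$, a contradiction. This is where we use $n\ge3$.

Thus $u$ and $\pi'\circ\Lambda$ are locally constant on the fibers of $\pi$. Near any interior point of $\mathcal D$ we can write
\[
u=\tilde u\circ\pi,\qquad \pi'\circ\Lambda=\Psi\circ\pi,
\]
with $\tilde u$ and $\Psi$ smooth. Since $\pi'\circ\Lambda$ is a submersion, $\Psi$ is a local diffeomorphism.

\smallskip
\emph{Step 3: the isometry.} Differentiate $\Psi(\gamma_z(\tau))=\gamma'_z\big(\tau+\tilde u(\gamma_z(\tau))\big)$ with respect to $\tau$, and recall that $\tau'$ is increasing. We get
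\begin{equation}\label{norm}
|\d\Psi(\theta)|_{g'}=|\theta|_g+\d\tilde u(\theta)
\end{equation}
for $\theta=\dot\gamma_z(\tau)$. By homogeneity, \eqref{norm} holds in an open cone of each tangent space in the domain of $\Psi$. Both sides are analytic in $\theta\ne0$, so it holds for all $\theta$. Replacing $\theta$ by $-\theta$ shows that $\d\tilde u=0$.

Therefore $\Psi$ is a local isometry, and $u$ is constant on $\mathcal D$. Since $u=0$ for $\tau=0$, we have $\tau'=\tau$ and $T'=T$. By continuity,
\begin{equation}\label{pull}
|\d\pi'(\cdot)|_{g'}=|\d\pi(\cdot)|_g\quad\text{on all of }\mathcal D .
\end{equation}

Extend $g$ past the boundary. For small $\eps>0$ there are no conjugate points on $\gamma_{z_0}([-\eps,T(z_0)])$. So $V(z_0,-\eps)$ is transversal to all $V(z_0,\tau)=V'(z_0,\tau)$, $0\le\tau\le T(z_0)$. Let $Y\subset\Gamma$ be a small $m$-dimensional submanifold through $z_0$ with this tangent space, and let $\mathcal D_Y$ be the part of $\mathcal D$ over $Y$. The geodesics $\gamma$ and $\gamma'$ are embedded, so $\pi$ and $\pi'$ map $\mathcal D_Y$ diffeomorphically onto neighborhoods of them. By \eqref{pull}, $\pi'\circ(\pi|_{\mathcal D_Y})^{-1}$ is an isometry. It sends the endpoints of $\gamma_z$ to those of $\gamma'_z$, so it agrees with $\iota_0$ and $\iota_1$.
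\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_local}]
In a manifold with strictly convex boundary, a shortest path between distinct boundary points is a geodesic that is transversal to the boundary at its ends and interior otherwise. So $\gamma$ is simple. Near $(a,b)$, the function $\rho=\rho_g$ is smooth, the map $(x,y)\mapsto(x,-\p_x\rho)$ is a local diffeomorphism, and
\[
S_g(x,-\p_x\rho)=(y,\p_y\rho).
\]
The function $\rho_{g'}$ is smooth there as well, since it equals $\rho$. By the first variation formula, any $g'$-minimizer from $x$ to $y$ has initial data $(x,-\p_x\rho)$ and final data $(y,\p_y\rho)$. Hence $S_{g'}=S_g$ near the initial data of $\gamma$.

The $g'$-minimizer $\gamma'$ from $a$ to $b$ is embedded, and only its two endpoints could be conjugate to each other. They are not, because the spaces $V'$ at the endpoints are determined by the scattering relation. So $\gamma'$ is simple, and Theorem~\ref{thm_main} applies.
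\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_global}]
Fix $a\in U$. For each $b\in\bo\setminus\{a\}$, Corollary~\ref{cor_local} gives an isometry $\Psi_b$ from a neighborhood of the geodesic $\gamma_{ab}$ into $M'$. It is the identity on $\bo$ near $a$ and near $b$. Its differential at $a$ is the identity on $T_a\bo$, and maps the inner unit normal of $g$ to that of $g'$. So it is a linear map $A$ that does not depend on $b$.

If $x$ is close enough to $\gamma_{ab}$, the segment from $a$ to $x$ lies in the domain of $\Psi_b$. Hence
\[
\Psi_b=\exp'_a\circ A\circ\exp_a^{-1}\quad\text{near }\gamma_{ab}.
\]
The geodesics $\gamma_{ab}$ cover $M$. So this formula defines a local isometry $\Psi:M\to M'$ that is the identity on $\bo$ and maps interior points to interior points. By compactness, $\Psi$ is a covering map. A boundary point has exactly one preimage, so $\Psi$ is a diffeomorphism.
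\end{proof}

\section{Finsler metrics}\label{sec_finsler}

Smooth Finsler metrics are never boundary rigid in their own class, since small canonical transformations change the metric without changing the data \cite{Ar,I}; see also \cite{ES}. The Finsler metrics that arise in anisotropic elasticity have an additional property, which was exploited for a different inverse problem in \cite{HILS}: they are analytic along the fibers. We say that a smooth, strongly convex Finsler metric $F$ is \emph{fiberwise analytic} if, near each point of $TM\setminus0$, it extends to a smooth function that is holomorphic in the fiber variable. Definitions~\ref{def_simple} and~\ref{def_rigid} make sense for such metrics, with the momentum given by the Legendre transform.

\begin{theorem}\label{thm_finsler}
Let $n\ge3$, and let $F_0$ be a reversible, fiberwise analytic Finsler metric on $M$. For a residual set of $\phi\in C^\infty(M)$, the metric $e^\phi F_0$ is rigid along each of its simple geodesics, among all reversible, fiberwise analytic Finsler metrics.
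\end{theorem}

\begin{proof}
The proof of Theorem~\ref{thm_main} uses the form of the metrics in three places.

First, Section~\ref{sec_prel} uses that $H_{pp}>0$, and that $H$ extends holomorphically in $p$, smoothly in $(t,x)$. These properties follow from strong convexity and from the holomorphic implicit function theorem.

Second, Section~\ref{sec_osc} multiplies the norm by $1+u_\lambda$. This stays in the conformal class, and the formula for the perturbed Hamiltonian is unchanged.

Third, the step after \eqref{norm} uses that both norms are even and analytic in $\theta\ne0$, which we have assumed.
\end{proof}

\end{document}
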